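\documentclass{amsart}
\usepackage{amssymb}
\usepackage{enumitem}
\usepackage[margin=1.2in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\cU}{\mathcal U}
\newcommand{\cE}{\mathcal E}
\newcommand{\sP}{\mathsf P}
\newcommand{\sh}{\mathsf h}
\newcommand{\hi}{\mathrm{hi}}
\newcommand{\lo}{\mathrm{lo}}
\newcommand{\inn}{\mathrm{in}}
\newcommand{\out}{\mathrm{out}}
\newcommand{\eff}{\mathrm{eff}}
\newcommand{\env}{\mathrm{env}}
\newcommand{\slow}{\mathrm{s}}
\newcommand{\fast}{\mathrm{f}}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title[Information acceleration in the Bose--Hubbard model]{Information acceleration in the translation-invariant Bose--Hubbard model}
\author{Claude}
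\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the Bose--Hubbard model on $\Z^d$ with constant nearest-neighbour hopping and constant on-site two-body interaction, without external field or driving. We prove that in sufficiently high dimension it has no linear light cone at bounded density. For every $\epsilon>0$, there are states with at most $t^\epsilon$ bosons per site that accumulate a fixed power of $t$ bosons per site and then carry a signal over distance $t^{1+\delta}$ in time $t$. Here $\delta>0$ is an absolute constant. Consequently, linear and almost linear Lieb--Robinson bounds fail for a state in which all moments of the local particle number are bounded. For this notion of bounded density and in high dimension, this answers a question of Kuwahara and Lemm for the standard model.
\end{abstract}
\maketitle

\section{Introduction}

The subject of this paper is the Schr\"odinger equation
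\begin{equation}\label{SE}
i\partial_t\psi_t=H\psi_t\qquad\text{on }\mathcal F(\ell^2(\Z^d)),
\end{equation}
where $\mathcal F$ is the bosonic Fock space and $H$ is the standard Bose--Hubbard Hamiltonian \eqref{H}.

Under \eqref{SE}, particles move at bounded speed. Information could move faster, because hopping amplitudes are large where bosons have accumulated. Kuwahara, Vu and Saito \cite{KVS} showed that specially designed time-dependent interactions can exploit this. It has remained open whether the Bose--Hubbard model does so by itself.

We prove that it does when $d$ is large. For every $\epsilon>0$ and all large $t$, we construct a state $\psi$ with at most $t^\epsilon$ bosons per site and observables $A,B$ of norm at most one such that
\begin{equation}\label{intro}
\bigl|\langle\psi,[A(2t),B(t)]\psi\rangle\bigr|\ge1,\qquad \operatorname{dist}(\operatorname{supp}A,\operatorname{supp}B)\ge t^{1+\delta}.
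\end{equation}
The exponent $\delta$ does not depend on $\epsilon$. If the occupation numbers stayed below $t^\epsilon$, the speed would be $O(t^\epsilon)$. The speed $t^\delta$ in \eqref{intro} is therefore produced by the dynamics. The Hamiltonian is fixed, and only the initial state is designed.

\subsection{Organization}
Section \ref{secSetup} contains the main result, Theorem \ref{main}, a comparison with earlier work, and an outline of the proof. Section \ref{secPrelim} collects tools. Section \ref{secProof} proves the theorem using an effective Hamiltonian, which is derived in Section \ref{secEff}.

\subsection{Notation}
We write $A(t)=e^{itH}Ae^{-itH}$, $n_x=a_x^*a_x$ and $N_X=\sum_{x\in X}n_x$. The symbols $O$, $o$, $\lesssim$, $\asymp$ refer to $t\to\infty$. Their constants may depend on all fixed parameters, but not on $t$ or on the position in the lattice. A sum of local terms is called $O(a)$ if its terms are $O(a)$ and each site meets boundedly many of them.

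\section{Setup and Main Results}\label{secSetup}

For real $J,U\ne0$, let
\begin{equation}\label{H}
\boxed{H=-J\sum_{|x-y|=1}a_x^*a_y+\frac U2\sum_xn_x(n_x-1).}
\end{equation}
This operator is bounded on each sector with a fixed number of bosons, so we work directly on $\Z^d$.

\subsection{Main result}

\begin{theorem}[Main result]\label{main}
There are absolute constants $d_0$ and $\delta>0$ with the following property. Let $d\ge d_0$, $J,U\neq0$ and $\epsilon>0$. For every sufficiently large $t$, there is a unit vector $\psi$ with a definite finite number of bosons such that:
\begin{enumerate}[label=(\roman*)]
\item In the state $\psi$, with probability one, $n_x\le t^\epsilon$ for all $x$.
\item In the state $e^{-itH}\psi$, with probability at least $1/2$, the origin holds at least $t^{1/31}$ bosons.
\item There are self-adjoint, number-conserving, finitely supported operators $A,B$ of norm at most one for which \eqref{intro} holds.
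\end{enumerate}
\end{theorem}

The proof gives $\delta=1/600$ and a very large $d_0$. We have optimized neither. The next corollary concerns the moment conditions by which bounded density is defined in \cite{LRZ,LRZ2,RSK}.

\begin{corollary}[No linear light cone at bounded density]\label{cor}
Let $d\ge d_0$ and $J,U\ne0$.
\begin{enumerate}[label=(\alph*)]
\item For every $p\ge1$ and all large $t$, there is a density matrix with $\tr(\rho N_X^p)\le|X|^p$ for all finite $X$ such that $|\tr(\rho[A(2t),B(t)])|\ge1$.
\item There are a single density matrix with $\sup_x\tr(\rho n_x^p)<\infty$ for all $p$ and a sequence of times $t\to\infty$ along which $\|[A(2t),B(t)]\rho\|_1\ge1/\log t$.
\end{enumerate}
In both cases $A,B$ depend on $t$. They are self-adjoint and number-conserving, have norm at most one, and are supported on sets of size polynomial in $t$ at distance at least $t^{1+\delta}$.
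\end{corollary}

A Lieb--Robinson bound in the form of \cite{KVS} approximates $A(t)\rho$ in trace norm by $A_R\rho$, where $A_R$ is the evolution of $A$ under the part of $H$ within distance $R$ of its support. Applying such a bound to $A(2t)$ and to $B(t)$ makes their commutator small if $R<t^{1+\delta}/2$. The corollary thus excludes every light cone $R\le t^{1+\delta'}$ with $\delta'<\delta$ and rapidly decaying tails.

\subsection{Literature review and discussion}

The finite speed of information in spin systems is due to Lieb and Robinson \cite{LR}. For bosons, particle transport was bounded in \cite{SHOE,FLS,KVS,EL}. Our starting point is the work of Lemm, Rubiliani and Zhang \cite{LRZ,LRZ2}. They bounded moments of the local particle number for long-range hopping, as a step towards Lieb--Robinson bounds. The Hamiltonian \eqref{H} satisfies their decay condition with every exponent, and the states in Corollary \ref{cor}(a) satisfy the density condition of \cite{LRZ}. Hence those hypotheses do not imply a linear light cone in general dimension.

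Linear or almost linear light cones are known for special states \cite{KS,YL,FLS}, and for translation-invariant states under strong $p$-body repulsion \cite{KL}. For general states with stretched-exponential occupation tails, the light cone is at most $t^d$ up to logarithms \cite{KVS,EL}. The table lists lower bounds.

\begin{center}
\begin{tabular}{|c|c|c|c|}
\hline
Interaction&Time dependence&Distance in time $t$&Ref.\\
\hline
not of Bose--Hubbard type&none&$e^{ct}$&\cite{EG}\\
designed density interaction&driven&$t^d$&\cite{KVS}\\
long-range, of degree $p\ge3$&driven&a power of $t$&\cite{RSK}\\
standard, as in \eqref{H}&none&$t^{1+\delta}$ for $d\ge d_0$&this work\\
\hline
\end{tabular}
\end{center}

Acceleration without driving was posed as an open problem in \cite{KVS}. Kuwahara and Lemm \cite[Question 1]{KL} asked whether time-independent Bose--Hubbard type Hamiltonians have a finite speed of information at bounded density, and they singled out \eqref{H}. To our knowledge, neither acceleration nor polynomial accumulation as in Theorem \ref{main}(ii) had been proved for this model.

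\subsection{Proof strategy and key challenges}

Following \cite{KVS}, we first build a region of high density and then send a signal through it. The initial state has to contain a machine that does the building. There are three difficulties.

First, the machine must be stable. A hop from $x$ to $y$ costs energy about $U(n_y-n_x)$, so a generic periodic pattern of large occupation numbers is frozen to high order in perturbation theory. This mechanism underlies the asymptotic localization of De Roeck and Huveneers \cite{DH}. We use it through Birkhoff and Schrieffer--Wolff normal forms; see \cite{BDL} for the latter. Only differences of occupation numbers matter, so the pattern remains frozen after adding a slowly varying profile of much greater height.

Second, bosons must be moved up this profile. We use plasmons, the quanta of Josephson oscillations between two adjacent, equally filled sites. Incoming plasmons are converted to another frequency, and the energy difference moves one boson across a chosen bond. A band edge prevents a second move. Repetition makes the step almost certain, as in optical pumping. The sequence of steps is stored in the arrival times of the plasmons.

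Third, the signal must survive next to the machine that built its medium. We send a plasmon close to a band edge of a high-dimensional sheet. The small density of states there suppresses inelastic scattering. High dimension also suppresses collisions between the plasmons that drive the machine.

\subsection{Future directions}

Our proof does not cover $d=2,3$. It also does not cover Mott states, a $t$-independent bound on $n_x$, or stretched-exponential occupation tails. The last case would call for normal forms whose order grows with $t$. The optimal exponent in \eqref{intro} is open.

\section{Preliminaries}\label{secPrelim}

Complex conjugation, the sublattice sign change and a rescaling of time reduce the problem to $U=1$ and $J>0$. Put $H_0=\frac12\sum_xn_x(n_x-1)$. We use the scales
\begin{equation}\label{scales}
N=\lfloor t^{1/30}\rfloor,\qquad M=\lfloor t^\theta\rfloor,\qquad n_*=M^{100},\qquad \mu=1/200.
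\end{equation}
The exponent $\theta=\theta(d,\epsilon)>0$ is so small that $n_*\le t^{\epsilon/2}$ and that each factor $M^{C(d)}$ below is at most $N^{0.01}$.

\subsection{Periodic operators}

\begin{lemma}\label{lemPer}
Let $\sh$ be a real symmetric periodic operator on $\ell^2(\Z^n)$ with $\min\operatorname{spec}\sh=0$. Assume that its off-diagonal entries are negative for nearest neighbours and zero otherwise. Then $\sh\varphi=0$ for a positive periodic $\varphi$. The lowest Bloch band attains zero only at momentum zero, where it is simple and has positive definite Hessian. For large $\Lambda$, the operator $\sP=1-\sh/\Lambda$ satisfies
\begin{equation}\label{heat}
\|\sP^m\|_{\ell^1\to\ell^1}\lesssim1,\qquad\|\sP^m\|_{\ell^1\to\ell^2}\lesssim m^{-n/4}.
\end{equation}
\end{lemma}

\begin{proof}
This is standard; compare \cite{KiSi}. The Perron--Frobenius theorem gives $\varphi$. The ground state representation $\langle\varphi f,\sh\varphi f\rangle\asymp\sum_{x\sim y}|f(x)-f(y)|^2$ compares each Bloch fibre with that of the Laplacian. This gives the claims about the band and the second bound. The first bound follows from $\sP\varphi=\varphi$ and the nonnegativity of the entries of $\sP$.
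\end{proof}

\subsection{Commutator expansion}\label{secMon}

Fix reference occupations $\bar n_x$, each zero or between $M/2$ and $2N$. The \emph{box} is the set of configurations with
\[
|n_x-\bar n_x|\le c\max(M,\bar n_x)^{0.6}\quad\text{for all }x,
\]
where $c>0$ is a sufficiently small constant.

A \emph{monomial} is an operator $X=a^{*k_+}f(n)a^{k_-}$. Here $k=k_+-k_-$ is an integer vector with $\sum_x k_x=0$, and $f$ is a rational function. Its degree $|k|=\sum_x|k_x|$ and its range are bounded independently of $t$. Suppose that $\bar n_x\lesssim\nu$ on the sites involved, and let $\nu^{0.6}\le\Delta\le\nu$. We say that $X$ has \emph{size} $a$ at scale $\Delta$ if $f$ is holomorphic on a polydisc of radius $\asymp\Delta$ around $\bar n$ and $|f|\lesssim a\nu^{-|k|/2}$ there. Its norm on the box is then $O(a)$. A hopping term has size $\nu$.

\begin{lemma}\label{lemMon}
If $X,X'$ have sizes $a,a'$, then $[X,X']$ has size $aa'/\Delta$. Up to size $aa'/\Delta^2$, it is given by the Poisson bracket. If $|k\cdot\bar n|\gtrsim\Delta$, then $[H_0,S]=-X$ has a solution of size $a/\Delta$.
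\end{lemma}

\begin{proof}
Both $XX'$ and $X'X$ are monomials with vector $k+k'$. Their coefficients are products of $f$, $f'$ and $(|k|+|k'|-|k+k'|)/2$ factors $n_x$, with all arguments shifted by $O(1)$. They differ only in these shifts, so Cauchy's estimates give the first two claims. Commuting with $H_0$ multiplies $f$ by the affine function $k\cdot n+O(1)$. We may divide by this function on a smaller polydisc.
\end{proof}

\subsection{Rungs and plasmons}

Let $\sigma$ denote the last lattice coordinate. A \emph{rung} is a pair of adjacent sites with $\sigma=0,1$. Our reference occupations will be equal on the two sites of certain rungs and zero elsewhere. We call the other sites \emph{empty}. All constructions respect the reflection $\sigma\mapsto1-\sigma$.

On an occupied rung, let the \emph{charge} $Q$ be the sum of the two occupation numbers, and let $p$ be half their difference. Put $E=JQ/2$ and $\Omega(Q)=2\sqrt E$. Evaluate the Hermite functions of degree $m\le m_0$ at $E^{-1/4}p$, restrict them to $|p|\le Q^{0.3}$, and orthonormalize. By Poisson summation, apart from a common normalization, these modifications are smaller than any power of $1/Q$. The integer $m_0$ is fixed last. We call $m$ the number of \emph{plasmons} and write $b,b^*$ for its ladder operators. With $e^{i\phi}$ the unit shift of $p$, we have
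\[
p=E^{1/4}(b+b^*)/\sqrt2,\qquad\phi=iE^{-1/4}(b-b^*)/\sqrt2.
\]

We obtain orthonormal product vectors with \emph{labels} $(Q_u,m_u)$ on occupied rungs and $n_x$ on empty sites. A vector is \emph{tame} if it is a combination of such vectors with $|Q_u-\bar Q_u|$, $m_u$ and $n_x$ bounded by a fixed constant.

\begin{lemma}\label{lemOsc}
Consider monomials of size $a$ at scale $\Delta=\nu^{0.6}$ that involve only empty sites and rungs with $Q\asymp\nu$. On tame vectors, up to any prescribed power of $1/t$, they act as matrices that change the labels by amounts bounded independently of $m_0$. A reflection-symmetric sum of such monomials that conserves all rung charges equals a function of the charges plus $O(a\nu^{-1/2})$. This function is holomorphic, with local terms $O(a)$, on polydiscs of radius $\asymp\Delta$.
\end{lemma}

\begin{proof}
A monomial multiplies by a holomorphic function of $p/\Delta$ and translates $p$ and $Q$ by bounded amounts. Expand it, together with the Hermite functions, by Taylor's formula. This is an expansion in $p/\Delta=O(\nu^{-0.35})$, $\phi=O(\nu^{-0.25})$ and $1/\nu$, whose terms are polynomials in $b,b^*$. Each $a_x$ or $a_x^*$ on an empty site gains a factor $\nu^{-1/2}$. Dependence of the coefficient on such an $n_x$ gains $1/\Delta$. Among the remaining terms, those linear in $p,\phi$ cancel by reflection symmetry.
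\end{proof}

\subsection{Normal forms}

Fix some linear combinations of the occupation numbers or labels. Call a term \emph{slow} if it conserves all of them. Call it \emph{fast} if it changes them by a definite nonzero vector. Write $X=X_\slow+X_\fast$ accordingly. We consider $H^0+X$, with $X$ a sum of local terms, in two situations.
\begin{enumerate}[label=(\Roman*)]
\item $H^0=H_0$, and $X$ consists of monomials of size $\nu$ at scale $\Delta$. Fast monomials satisfy $|k\cdot\bar n|\gtrsim\Delta$. Put $\varepsilon=\nu/\Delta^2$.
\item $H^0$ is a sum of local functions of the labels. The terms of $X$ are $O(a)$ and change the labels by bounded amounts. Fast transitions change $H^0$ by $\gtrsim\Gamma$ in absolute value. Put $\varepsilon=a/\Gamma$.
\end{enumerate}
The scales may depend on the position, provided they are comparable at nearby fast terms. The lower bounds are required for the terms generated up to a fixed order.

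\begin{lemma}[Elimination]\label{lemNF}
Assume $\varepsilon\lesssim M^{-\mu}$, and assume that the numbers of bosons and of fast terms are polynomial in $t$. For any $C$, there is a unitary $\cU=e^{S_1}\cdots e^{S_q}$ such that
\[
(H^0+X)\cU\Phi=\cU(H^0+Z)\Phi+O(t^{-C})\|\Phi\|,
\]
where $Z$ is a sum of slow local terms. This holds for $\Phi$ supported in a fixed smaller box in case \textup{(I)}, and for tame $\Phi$ in case \textup{(II)}. Each order in $Z$ gains a factor $\varepsilon$. With $[H^0,S_1]=-X_\fast$, the first three orders are
\begin{equation}\label{Z}
X_\slow+\tfrac12[X_\fast,S_1]_\slow+\Bigl(\tfrac12[[X_\slow,S_1],S_1]+\tfrac13[[X_\fast,S_1],S_1]\Bigr)_\slow.
\end{equation}
Other local operators are conjugated according to their commutator series, with the same accuracy. Changing the reference occupations by $O(1)$ changes $\cU\Phi$ by $O(t^{-C})\|\Phi\|$ and does not change the formula for $Z$.
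\end{lemma}

\begin{proof}
Suppose that all terms of order less than $m$ are slow. Let $[H^0,S_m]$ be minus the fast part of order $m$. A commutator with $S_m$ gains $\varepsilon^m$, by Lemma \ref{lemMon} in case (I) and directly in case (II). Formal conjugation by $e^{S_m}$ therefore removes this part and changes only higher orders. This gives $Z$ and \eqref{Z}. The range of $Z$ depends only on $q$ and on the range of $X$.

To define the unitaries, restrict each local term of $S_m$ on the sites it involves. In case (I) restrict to the box, and in case (II) to labels within $m_0$ of their reference values. The result is bounded and anti-Hermitian.

These restrictions have negligible effect on $e^{sS_m}\Phi$ for $0\le s\le1$. In case (I), the Hermitian part of $e^{\pm n_x}S_me^{\mp n_x}$ involves only terms containing $x$. In our applications its norm is $O(\max(M,\bar n_x)^{0.4})$. By Gronwall's inequality, the amplitude for crossing a fixed fraction of the box is smaller than any power of $1/t$. In case (II), use the weights $M^{\pm c'\lambda}$, where $\lambda$ is a label and $c'$ is so small that the conjugated terms remain $O(1)$. The amplitude for changing a label by a fixed fraction of $m_0$ is then $O(M^{-c''m_0})$, with $c''$ independent of $m_0$.

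Now apply Taylor's formula to $e^{-sS_m}Ye^{sS_m}\Phi$. In the remainder, the iterated commutator acts on $e^{sS_m}\Phi$, so it obeys its formal bound up to the errors just estimated. All other norms and numbers of terms are polynomial in $t$. Choose $q$ and then $m_0$ large. The last claim follows from Duhamel's formula, since only the restrictions depend on the reference occupations.
\end{proof}

\section{Proof of Theorem \ref{main}}\label{secProof}

\subsection{The reference configurations}

Write $d=D+D'+3$ with $D=7000$ and $D'$ large. Rungs are indexed by $(j,k,l,z)\in\Z^D\times\Z\times\Z\times\Z^{D'}$. Let $K=4N^2$. For each $|j|_\infty\le t^2$, put $\varsigma=(-1)^{j_1+\dots+j_D}$ and occupy the following rungs.
\begin{itemize}
\item The \emph{high} rungs $(j,2\varsigma k,0,0)$, $0\le k\le K$, form \emph{column} $j$. Their charges are $Q_{j,k}$. The high rungs with $k=0$ form the \emph{sheet}.
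\item For $1\le k\le K$, the \emph{gate} $(j,k)$ consists of the \emph{valve} $(j,\varsigma(2k-1),0,0)$ and the two \emph{guides}
\[
\{(j,\varsigma(2k-1),l,z):|z|_\infty\le t^2\},\qquad l=1,2.
\]
These rungs are called \emph{low}.
\end{itemize}
Two high rungs are adjacent only within the sheet. Two low rungs are adjacent only within one gate. A valve lies between consecutive rungs of its column, and its only low neighbour is the centre $z=0$ of guide $1$.

Let $P$ be a large even constant. Choose $c_j\in(0,1)$ for each column, $c_u\in(0,1)$ for each low rung, and $\alpha\in(0,1)$ for each guide and each valve. Choose them $P$-periodic in all coordinates and, within a period cell, linearly independent over $\mathbb Q$. A low rung has reference charge
\begin{equation}\label{low}
\bar Q_u=\lfloor2(M+\alpha M^{0.6+\mu}+c_uM^{0.6})\rfloor.
\end{equation}
Name the guides of a gate ``in'' and ``out''. Guide $1$ is ``in'' when $\lfloor k/P\rfloor$ is even and ``out'' otherwise. Put
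\[
g_j(s)=s+c_js^{0.6},\qquad\gamma_j=-4J^2\sum_{j'\sim j}(c_j-c_{j'})^{-3},\qquad F^0_{j,k}=\sqrt J\,M^{0.1+\mu}(\alpha_\inn-\alpha_\out).
\]
The sum runs over neighbours in the sheet. A profile $Q=(Q_{j,k})$ is \emph{admissible} if there are $s_k\in[n_*,N]$ with $|s_k-s_{k+1}|\le1$ such that
\begin{equation}\label{adm}
\begin{gathered}
Q_{j,0}=2g_j(s_0)+O(1),\qquad Q_{j,k}=2g_j(s_k)+O(s_k^{0.2}),\\
\tfrac12(Q_{j,k-1}-Q_{j,k})+\mathbf 1_{k=1}\gamma_js_0^{0.2}=F^0_{j,k}+O(M^{0.1}).
\end{gathered}
\end{equation}
Such a profile and \eqref{low} define reference occupations, equal to half the charge on each rung site.

Given a constant $r$, call a product vector \emph{dilute} if the low rungs have charges \eqref{low}, the empty sites hold no bosons, and all plasmons lie in guides, at mutual distances greater than $r$ and with $|z|_\infty\le t^2/2$. Let $\Pi$ be the projection onto these vectors. Put $w=M^{0.1}$ and $v=N^{0.1}$.

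\subsection{Three propositions and the conclusion}

\begin{proposition}[Effective Hamiltonian]\label{propEff}
There is a constant $r$ such that the following holds for sufficiently large fixed $P$. For each admissible reference profile, there is a unitary $\cU$ with
\begin{equation}\label{inter}
H\cU\Phi=\cU H_\eff\Phi+O(t^{-10})\|\Phi\|
\end{equation}
for tame $\Phi$ with at most one high plasmon. It is a bounded product of exponentials of finite-range sums. Their terms have norm $O(N)$, conserve the particle number and commute with the box condition at each site. For profiles differing by $O(1)$, the vectors $\cU\Phi$ differ by $O(t^{-10})\|\Phi\|$.

The operator $H_\eff$ does not depend on the reference profile. It has range at most $r$, changes labels by bounded amounts, and is $P$-periodic in $j$ away from the boundary. It conserves the total charge of each column and the number of high plasmons. Let $H_\env$ be its restriction to states without high plasmons.
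\begin{enumerate}[label=(\alph*)]
\item On dilute vectors, $H_\env$ is the sum of a local energy function $\cE(Q)$ and one-plasmon operators for the gates. Moving one boson from rung $(j,k)$ to $(j,k-1)$ changes $\cE$ by
\begin{equation}\label{cost}
\tfrac12(Q_{j,k-1}-Q_{j,k}+1)+\begin{cases}o(1),&k\ge2,\\ \gamma_js_0^{0.2}+O(1),&k=1.\end{cases}
\end{equation}
For large $t$, the bound $O(1)$ is independent of the constants in \eqref{adm}. A second such move costs $1+o(1)$ more than the first.
\item The one-plasmon operator of gate $(j,k)$ is $(\lambda_\inn+h_\inn)\oplus(\lambda_\out+h_\out)+V$. Each $h_\bullet=w(\sh_\bullet+o(1))$ is periodic and independent of $Q$, has spectral minimum zero, and has $\sh_\bullet$ as in Lemma \ref{lemPer}. The number
\[
F_{j,k}:=\lambda_\inn-\lambda_\out=F^0_{j,k}+O(w)
\]
satisfies $F_{j,k+P}=-F_{j,k}$ away from the ends of the column. The operator $V$ is supported in $|z|_\infty\le r$ and has norm $o(w)$. Its diagonal blocks conserve $Q$. Its block from ``in'' to ``out'' performs the move in \textup{(a)} and acts on the plasmon as
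\begin{equation}\label{Raman}
\beta\bigl(|0_\out\rangle\langle0_\inn|+o(1)\bigr),\qquad|\beta|\asymp M^{-1/2-10\mu}/s_k.
\end{equation}
\item Let $s_0=N$. With one high plasmon within bounded distance of the sheet,
\[
H_\eff=H_\env+2\sqrt{JN}+v(\sqrt J\,c+\mathsf L)+O(1).
\]
Here $c$ multiplies the plasmon wave function by $c_j$, and $\mathsf L\ge0$ is the graph Laplacian on the sheet with weights $16J^{5/2}(c_j-c_{j'})^{-4}$. The term $O(1)$ acts within distance $r$ of the plasmon. The off-diagonal terms of $H_\env$ are $O(M)$. So is the change in its diagonal under a bounded local change of labels that conserves the column charges.
\end{enumerate}
\end{proposition}

\begin{proposition}[Accumulation]\label{propLoad}
If $D'$ is large enough, there are a unit vector $\psi$ with $n_x\le2n_*$ for all $x$ and an admissible profile $Q^*$ with $s_0=N$, periodic away from the boundary, such that
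\[
\|e^{-isH}\psi-\cU\Pi\Phi(s)\|=o(1),\qquad\Phi(s)=e^{-is\cE(Q^*)}|Q^*\rangle\otimes\Xi(s)\qquad(t\le s\le2t).
\]
Here $\Xi(s)$ is a state of guide plasmons evolving under the periodic operators in Proposition \ref{propEff}\textup{(b)}.
\end{proposition}

\begin{proposition}[Signal]\label{propSig}
There are unit vectors $f,f'$ on the sheet, with supports at distance $\gtrsim tN^{0.06}$, such that for large $t$,
\[
\|e^{-itH}\cU b^*(f)\Pi\Phi(t)-\cU b^*(f')\Pi\Phi(2t)\|\le1/10.
\]
\end{proposition}

Propositions \ref{propLoad} and \ref{propSig} are proved in Sections \ref{secLoad} and \ref{secSig}.

\begin{proof}[Proof of Theorem \ref{main}]
Parts (i) and (ii) follow from Proposition \ref{propLoad}, since $\cU$ preserves the box.

On a set of sheet rungs, let $|0\rangle$ be the state with charges $Q^*$ and no plasmons, and let $|f\rangle=b^*(f)|0\rangle$. On the supports of $f$ and $f'$, respectively, define
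\[
B_0=|f\rangle\langle0|+|0\rangle\langle f|,\qquad A_0=i|f'\rangle\langle0|-i|0\rangle\langle f'|.
\]
Let $A,B$ be their conjugates by $\cU$, keeping in the exponents only the terms within distance $t$ of the respective support. The local terms have norm $O(N)\ll t$. The usual Lieb--Robinson bound for bounded finite-range interactions \cite{LR,NSY} therefore shows that this truncation changes the operators by $o(1)$ in norm.

By the last two propositions, $\langle\psi,A(2t)B(t)\psi\rangle$ is within $1/10+o(1)$ of $-i$. The commutator expectation is $2i$ times its imaginary part. The supports are at distance $\gtrsim t^{1+1/500}$, which proves (iii) with $\delta=1/600$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
Take $\epsilon=1/(2p)$. Let $\rho$ be the uniform mixture of $\lceil t\rceil$ translates of $\psi$ in the $\sigma$ direction, with spacing $\lceil t^2\rceil$. The initial vector and all approximate solutions used above have their bosons within bounded distance of $\sigma=0$. Thus $\tr(\rho n_x^p)\le1$, and Minkowski's inequality gives the density bound.

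Let $A_i$ be the translates of $A$. Let $P_i$ be the box projection at the corresponding translate of one site in $\operatorname{supp}A_0$. Then $A_i=P_iA_iP_i$. The operator $\sum_iA_i\prod_{i'\ne i}(1-P_{i'})$ has norm at most one and acts as $A_i$ on the approximate solutions of the $i$-th translate. Treating $B$ in the same way proves (a).

For (b), take $\rho=\sum_p2^{-p}\rho_p$, where $\rho_p$ comes from (a) at a time $t_p\ge\exp(2^p)$. Choose the times so that the particle numbers are distinct. The trace norm then splits over the sectors. Each moment is bounded by one for all but finitely many $\rho_p$, and is finite for the others.
\end{proof}

\subsection{Proof of Proposition \ref{propLoad}}\label{secLoad}

1. \emph{The sequence of moves.} For integers $n_*\le a\le N$, put $s_k=\max(n_*,a-k)$. Let $[\,\cdot\,]$ denote a nearest integer and let $C_0$ be a large integer. At stage $a$ we want
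\[
Q_{j,0}=\lfloor2g_j(a)\rfloor+C_0,\qquad Q_{j,k}=x_{j,k}-\sum_{k'=1}^k[2F_{j,k'}]\quad(k\ge1),
\]
where $x_{j,k}=\lfloor2g_j(s_k)+2\gamma_js_k^{0.2}\rfloor$, lowered by one on a terminal segment of the column. That segment is initially empty and supplies the bosons. Since $K=4N^2$, it never reaches $k\le N$. The partial sums of $[2F_{j,k}]$ are $O(M^{0.2})$ by Proposition \ref{propEff}(b), with ties rounded towards zero.

To pass from $a$ to $a+1$, fill the rungs in the order $k=0,1,2,\dots$. Each needs at most three bosons. Take each boson from the outermost rung not yet lowered, and move it inwards one gate at a time. Not counting the boson in transit, $x_{j,k}$ remains nonincreasing in $k$ with bounded steps. All intermediate profiles are admissible. By \eqref{cost}, the cost of each move is $F_{j,k}+e$ with
\begin{equation}\label{mismatch}
-0.3\le e\le C.
\end{equation}
For $k=1$, this follows from $e=C_0/2+O(1)$.

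In one \emph{round}, columns in a single residue class modulo $P$ each make at most one move. For $P\gg r$, their energy changes add and their gate operators do not affect each other. All columns finish a stage before the next stage begins. There are $O(N^4)$ rounds. We give each round $N^4$ time slots of length $\tau=N^{20}$. There are at most $N^9$ slots, and they end long before time $t$.

\medskip
2. \emph{One scattering event.} Fix a move. Up to a constant, a plasmon at its gate has Hamiltonian $h_0+V$, where $h_0=h_\inn\oplus(h_\out+e)$. We extend the guides periodically to all of $\Z^{D'}$. Let $G(E)$ and $\varrho(E)$ be the compressions of $(h_0-E-i0)^{-1}$ and of the spectral density of $h_0$ to $|z|_\infty\le r$.

By Lemma \ref{lemPer} and analytic perturbation theory, $h_\bullet/w$ has a single, uniformly nondegenerate band minimum. The Morse lemma gives, at kinetic energy $0<E=O(1)$ in either guide,
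\begin{equation}\label{dos}
\varrho_\bullet(E)=w^{-1}(E/w)^{D'/2-1}\bigl(c_\bullet|\varphi_\bullet\rangle\langle\varphi_\bullet|+o(1)\bigr),\qquad c_\bullet>0.
\end{equation}
The last factor is smooth in $E/w$. It follows that $\|G\|\lesssim1/w$, with the same bound on derivatives at fixed distance from the two thresholds. Since $\|V\|=o(w)$, the matrix $T=(1+VG)^{-1}V$ is given by its Neumann series. As $G$ is block diagonal, the off-diagonal block of $T$ again has the form \eqref{Raman}.

Let $\eta=N^{-10}$, and let $I\subset(0.4,0.6)$ be an interval of length $\eta$. Take $\chi$ to be a rescaled fixed smooth bump supported in $I+e$, normalized so that $\zeta^-=\chi(h_0)\delta_{0_\inn}$ has norm one. By \eqref{mismatch}, its energies stay away from both thresholds. The function
\[
\zeta(s)=\int e^{-iEs}\chi(E)\bigl(1-(h_0-E-i0)^{-1}T(E)\bigr)\delta(h_0-E)\delta_{0_\inn}\,dE
\]
solves the Schr\"odinger equation for $h_0+V$. We have $V\zeta(s)=\int e^{-iEs}\chi T\varrho\,\delta_{0_\inn}\,dE$, which decays rapidly for $|s|\gg1/\eta$. By Duhamel's formula, $\zeta(s)=e^{-ish_0}\zeta^\pm$ for $\pm s\ge\tau/2$, up to any power of $1/t$, where
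\[
\zeta^+=\zeta^--2\pi i\sum_x(\chi T\varrho\,\delta_{0_\inn})_x(h_0)\,\delta_x.
\]
By \eqref{Raman} and \eqref{dos}, the conversion probability is
\begin{equation}\label{conv}
\|\zeta^+_\out\|^2\gtrsim|\beta|^2M^{-C(d)},\qquad\text{so that }\|\zeta^+_\out\|^2\ge N^{-3}.
\end{equation}

If the move has already been made, then $e$ is replaced by $e+1+o(1)$. The ``out'' channel is now closed on $I+e$. The same construction gives a scattering solution with no conversion.

Finally, stationary phase at the band minimum gives, for all these asymptotic states,
\begin{equation}\label{disp}
\|e^{-ish_0}\zeta^\pm\|_\infty\lesssim N^6\tau^{-D'/2}\qquad(|s|\ge\tau/2).
\end{equation}
To see this, insert a fixed cutoff in $h_0/w$ and write the narrow energy cutoff as a Fourier integral. The $L^1$ norm of its Fourier transform is at most $\eta^{-1/2}M^{C(d)}$. The same representation and the finite range of $h_0$ show that the mass in $|z|_\infty\ge t^2/4$ is smaller than any power of $1/t$ for $|s|\le2t$.

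\medskip
3. \emph{The approximate solution.} In each slot, send one plasmon to each gate that is active in that round. Time zero of Step 2 is the middle of the slot. For each gate, choose the intervals $I$ successively so that they are disjoint and the intervals $I+e$ are also disjoint. This is possible because $N^9\eta\to0$. Distinct plasmons then occupy orthogonal spectral subspaces of the free evolution, so their joint asymptotic states can be treated as tensor products.

Let $\Phi(0)$ consist of the initial profile and all the incoming packets. Call a plasmon a \emph{spectator} outside its own slot, and let spectators evolve freely. At the start of a slot, an active column has a state
\[
\sum_{i=0,1}|Q^{(i)}\rangle\otimes b^*(e^{i\tau h_0/2}\zeta^-)\,\Xi_i,
\]
where $i$ records whether the move has been made. During the slot, evolve the profile and this plasmon by the corresponding scattering solution, restoring the constant phases. At the end, replace that solution by its outgoing asymptotic form. The resulting map between asymptotic states is an isometry.

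By \eqref{conv}, the component $i=0$ has squared norm at most $(1-N^{-3})^{N^4}\le e^{-N}$ at the end of the round. We discard it. This defines $\Phi(s)$ for $0\le s\le2t$ as a product over columns. Its jumps sum to less than any power of $1/t$. After the last round it has the form in the proposition.

\medskip
4. \emph{Errors.} In this step, $C$ in an exponent is absolute. There are at most $t^{CD}$ plasmons. In the tensor factor of a spectator, the state is a sum of at most three terms with coefficient vectors of norm $O(1)$. They correspond to conversion, no conversion, and arrival after the move. Each wave function obeys \eqref{disp}. Hence the amplitude for a given spectator to occupy a given rung is $O(t^C\tau^{-D'/2})$.

Let $H_1$ be $\cE(Q)$ plus the second quantization of all the one-plasmon operators. Between jumps, $\Phi$ fails to solve the equation for $H_1$ only because the operators $V$ also act on spectators. Thus
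\[
\|(i\partial_s-H_1)\Phi\|\lesssim t^{CD}\tau^{-D'/2}.
\]
Two simultaneously active plasmons lie in columns at distance at least $P$. Any close pair therefore contains a spectator. Summing over pairs, the component of $\Phi$ with two plasmons within distance $3r$ obeys the same bound. The commutator $[\Pi,H_1]$ has norm $O(t^{CD})$, because $\cE(Q)$ commutes with $\Pi$. It acts only on that component and near $|z|_\infty=t^2/2$.

On dilute vectors, $H_\eff=H_1$. By \eqref{inter},
\begin{equation}\label{err}
\|(i\partial_s-H)\cU\Pi\Phi\|\lesssim t^{CD}\tau^{-D'/2}+t^{-10}.
\end{equation}
Since $\tau\asymp t^{2/3}$, this is $O(t^{-10})$ once $D'$ exceeds an absolute constant. We change the reference profile after each round, at cost $O(t^{-10})$. Duhamel's formula proves the proposition with $\psi$ the normalization of $\cU\Pi\Phi(0)$. This vector lies in the initial box, so $n_x\le2n_*$.\qed

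\subsection{Proof of Proposition \ref{propSig}}\label{secSig}

1. \emph{Reduction.} First omit the spectators and extend $Q^*$ periodically in $j$. Consider one high plasmon together with a bounded number of other labels that differ from their reference values. Call the latter labels the \emph{excitation}. We only use excitations generated by boundedly many applications of $H_\eff$.

The top of the spectrum of $\sqrt Jc+\mathsf L$ on the sheet exceeds $\max_j\sqrt Jc_j$, because $\mathsf L$ has positive diagonal. Apply the sublattice sign change to the plasmon and subtract a constant. By Proposition \ref{propEff}(d), $-H_\eff$ becomes
\[
h+V,\qquad h=v\Lambda(1-\sP).
\]
On the sheet, $\sP$ is as in Lemma \ref{lemPer}. On the other high rungs it is diagonal, with entries in $[0,1-c]$. The operator $V$ maps each basis vector under consideration to boundedly many basis vectors, with coefficients $O(M)$. Here we use that $H_\env$ is diagonal away from the excitation.

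Decompose with respect to the total quasimomentum $\kappa$ for translations by $P\Z^D$. A fibre has the translation classes of basis vectors as its basis. A matrix element that displaces the plasmon by $j$ acquires the factor $e^{-i\kappa\cdot j}$.

The part of the fibre with no excitation contains the normalized periodic vector $\varphi$. Let $\pi$ project onto it. On the rest of that part, $\sP^m$ decays exponentially. Translations act freely on nonempty excitations. Each class of them therefore contributes a full copy of the plasmon's position space, on which \eqref{heat} applies.

Put $\ell=\lfloor v^{1/5}\rfloor$ and, in the fibre $\kappa=0$, define
\[
R=(v\Lambda)^{-1}\sum_{m<\ell}\sP^m(1-\pi).
\]
Then
\begin{equation}\label{R}
\|R\|_{\ell^1\to\ell^1}\lesssim\ell/v,\qquad\|h(0)R-(1-\pi)\|_{\ell^1\to\ell^2}\lesssim\ell^{-D/4}.
\end{equation}

\medskip
2. \emph{Approximate eigenvectors.} For complex $|\kappa|\le\ell^{-2}$, let $Y=h(\kappa)-h(0)+V(\kappa)$. On the vectors under consideration, its $\ell^1$ norm is $O(v\ell^{-2})$. Starting from $\xi_0=\varphi$, define for $1\le m\le D$
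\[
\omega_m=\langle\varphi,Y\xi_{m-1}\rangle,\qquad\xi_m=-R\Bigl(Y\xi_{m-1}-\sum_{i=1}^m\omega_i\xi_{m-i}\Bigr).
\]
The bracket is orthogonal to $\varphi$. By induction, $\|\xi_m\|_1\lesssim\ell^{-m}$ and $|\omega_m|\lesssim v\ell^{-m-1}$. Put $\xi=\sum_m\xi_m$ and $\omega=\sum_m\omega_m$. Summing the recursion and using \eqref{R} gives
\begin{equation}\label{quasi}
\|\xi-\varphi\|_2\lesssim\ell^{-1},\qquad\|(h(\kappa)+V(\kappa)-\omega)\xi\|_2\lesssim v\ell^{-D/4}=o(1/t).
\end{equation}
For real $\kappa$ the operator is symmetric, so we may replace $\omega$ by its real part in \eqref{quasi}.

For $V=0$, the recursion is ordinary perturbation theory for the lowest band $v\omega^0(\kappa)$ of $h$, up to exponentially small errors. Every term of $\omega$ containing $V$ is $O(M)$. Thus $\omega=v\omega^0+O(M)$, and Cauchy's estimate gives
\begin{equation}\label{vel}
\nabla\omega=v\nabla\omega^0+O(M\ell^2)=v\nabla\omega^0+o(v\ell^{-2})\qquad(|\kappa|\le\tfrac34\ell^{-2}).
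\end{equation}

\medskip
3. \emph{A wave packet.} Fix a real $\kappa_*$ with $|\kappa_*|=\ell^{-2}/2$. Superpose the vectors $\xi(\kappa)$ with a normalized smooth bump of radius $\beta_0\ell^{-2}$ around $\kappa_*$. By \eqref{quasi}, multiplication by $e^{is\omega(\kappa)}$ gives an approximate solution with integrated error $o(1)$ for $0\le s\le t$. Up to $O(1/\ell)$ in norm, it is a single plasmon on the sheet with no excitation.

By \eqref{vel} and Lemma \ref{lemPer}, its central velocity has modulus $\asymp v\ell^{-2}\asymp N^{0.06}$. By Plancherel's theorem, its root mean square distance from the moving centre is
\[
O(\ell^2)+(C\beta_0+o(1))\,s\,v\ell^{-2}.
\]
Take $\beta_0$ small. By Chebyshev's inequality, we may truncate the initial and final plasmon wave functions to balls at distance $\gtrsim tN^{0.06}$, with total error at most $1/20$. These truncations, normalized and with the constant phase included, are $f$ and $f'$. By nonstationary phase, the packet has negligible mass at $|j|_\infty\ge t^2/2$, so the periodic extension is harmless.

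Finally, restore the spectators $\Xi$. The packet and its excitations stay within bounded distance of $z=0$. When no spectator is within distance $r$ of that region, $H_\eff$ acts on the two parts separately. Projecting onto this event produces an error bounded as in \eqref{err}. Now \eqref{inter} and Duhamel's formula complete the proof.\qed

\section{Proof of Proposition \ref{propEff}}\label{secEff}

We apply Lemma \ref{lemNF} several times. The orders are chosen so that the total error is $O(t^{-10})$. They determine the range $r$, and they do not depend on $P$. We then take $P\gg r$. Only finitely many integer combinations of the numbers $c_j,c_u,\alpha$ occur. By linear independence, the nontrivial ones are bounded away from zero. Near a high rung, $\nu$ denotes the local level $s_k$, so $M\le\nu^{0.01}$.

\subsection{Separating the high sites}

Apply case (I) with $\Delta=\nu$, conserving the total charge of the high sites. A fast monomial has $|k\cdot\bar n|\gtrsim\nu$. The generators are $O(1)$, and the terms of order $m$ have size $\nu^{2-m}$.

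By \eqref{Z}, there are two kinds of second-order terms. A fast bond with occupations $n,n'$ contributes
\begin{equation}\label{diag}
J^2\Bigl(\frac{n(n'+1)}{n-n'-1}+\frac{n'(n+1)}{n'-n-1}\Bigr)=J^2\,\frac{2nn'+(n-n')^2+n+n'}{(n-n')^2-1}.
\end{equation}
Two fast hops $x\to y\to x'$ with slow product contribute $a_{x'}^*fa_x$, where
\begin{equation}\label{hop}
f=\frac{J^2}2\sum_{n\in(n_x,n_{x'})}\Bigl(\frac{n_y+1}{n-n_y}-\frac{n_y}{n-n_y+1}\Bigr)=\frac{J^2}2\sum_{n\in(n_x,n_{x'})}\frac{n+1}{(n-n_y)(n-n_y+1)}.
\end{equation}

Write the transformed Hamiltonian as $H_\hi+H_\lo+W$. Here $H_\lo$ is the original Hamiltonian on the sites that are not high. The operator $H_\hi$ consists of the terms that create and annihilate only on high sites, with all other occupation numbers set to zero. It is the original Hamiltonian on the high sites plus monomials of size $1$.

On the box, each pair of operators on the other sites, and each dependence on their occupations, gains $M/\nu$. Expanding \eqref{diag} and \eqref{hop} gives
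\begin{equation}\label{W}
W=\sum_{x\sim y}\frac{2J^2}{\nu}n_y+\sum_{x\sim y\sim x'}\frac{2J^2}{\nu^2}n_y\,a_{x'}^*a_x+O(M\nu^{-1.4}),
\end{equation}
with $x\ne x'$ high and $y$ not high. Taylor expansion in the variables $n_y/\nu$ also writes every term of $W$, to the required accuracy, as a finite sum of products of a high monomial and a polynomial on the other sites.

\subsection{Freezing the charges}

Apply case (I) separately to $H_\hi$ and $H_\lo$, with $\Delta=\nu^{0.6}$ and with $\nu=M$ for $H_\lo$. For $H_\hi$, conserve the column charges. For $H_\lo$, conserve the charges of the low rungs. Nonresonance follows from \eqref{adm} and \eqref{low}. Terms of order $m$ have size $\nu^{1.2-0.2m}$. We claim that, on tame vectors, each transformed operator has the form
\begin{equation}\label{Hprime}
H'=\cE_0(Q)+\sum_u\Omega(Q_u)m_u+\sum_{u\sim u'}q_{uu'}+O(1),
\end{equation}
where $\cE_0$ is the expectation with no plasmons and no bosons on empty sites, and
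\begin{equation}\label{q}
q_{uu'}=16(J\nu)^{5/2}\delta_{uu'}^{-4}(b_u-b_{u'})^*(b_u-b_{u'})+\text{terms $bb,\ b^*b^*$ of the same order}.
\end{equation}
Here $\delta_{uu'}=(Q_u-Q_{u'})/2$, and the sum runs over unordered adjacent pairs.

Expanding the hopping within one rung gives a function of $Q$ plus $p^2+E\phi^2+O(1)$. This yields $\Omega m$. By Lemma \ref{lemOsc}, charge-conserving terms of size at most $\nu^{1/2}$ contribute only to $\cE_0$ and to $O(1)$. This covers all orders $m\ge4$. It also covers the second- and third-order terms involving empty sites, since a hop from a rung to an empty site has denominator $\asymp\nu$ and generator of size $1$. Terms that move charge within a column contain a monomial from the previous subsection, so they have size $1$.

It remains to evaluate \eqref{Z} on bonds between occupied rungs. The last term there has no slow part, because the graph of rungs is bipartite. At second order, \eqref{diag} has leading part $2E^2/(n-n')^2$. On the two bonds joining $u$ to $u'$, we have $n-n'=\delta_{uu'}\pm(p_u-p_{u'})$. The nonconstant part of their sum is therefore
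\[
12E^2\delta_{uu'}^{-4}(p_u-p_{u'})^2+O(1).
\]

At third order we use Poisson brackets and action--angle variables. We may freeze the factors $\sqrt{n_x}$, at a relative cost $O(\nu^{-0.39})$ in size. Let $\vartheta_\sigma$ be the phase difference across the bond from $u$ to $u'$ in layer $\sigma$. The flow of $S_1$ displaces the phases at its ends by $\pm2E\delta_{uu'}^{-2}\sin\vartheta_\sigma$. The second-order displacement has no slow part. Thus $\frac12[[X_\slow,S_1],S_1]_\slow$, applied to the rung term $-2E\cos\phi_u$, contributes
\[
4E^3\delta_{uu'}^{-4}\cos\phi_u\,\bigl((\sin\vartheta_0-\sin\vartheta_1)^2\bigr)_\slow=4E^3\delta_{uu'}^{-4}\cos\phi_u\,\bigl(1-\cos(\phi_u-\phi_{u'})\bigr).
\]
Adding the contribution of $u'$ gives $4E^3\delta_{uu'}^{-4}(\phi_u-\phi_{u'})^2+O(1)$. Substituting $b,b^*$ and normal ordering proves \eqref{Hprime} and \eqref{q}.

For the high sites, $\cE_0$ is the sum of three parts:
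\begin{itemize}
\item the single-rung energies $\frac14Q^2-(J+\frac12)Q+\frac12\Omega(Q)$;
\item the terms $4J^2\nu^2\delta_{uu'}^{-2}$ for adjacent rungs of the sheet;
\item holomorphic remainders, of size $\nu^{0.6}$ on the sheet and of size $1$ elsewhere.
\end{itemize}
Cauchy's estimates at scale $\nu^{0.6}$ give \eqref{cost} and the statement about a second move, with $\cE_0$ in place of $\cE$.

Conjugating the high factors of $W$ changes them by relative size $\nu^{-0.2}$. Let $T_y$ be the inward move across the valve $y$, acting on the labels. The part of the conjugated $W$ that conserves column charges is therefore
\begin{equation}\label{Wprime}
\sum_{y}\frac{2J^2}\nu(T_y+T_y^*)\,\widehat Q_y+W_\lo+O(M\nu^{-1.2}).
\end{equation}
Here $W_\lo=O(M/\nu)$ does not act on high labels, and $\widehat Q_y=\cU_\lo^*Q_y\cU_\lo$ is the conjugated valve charge.

\subsection{The valve charge}

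Add $\lambda Q_y$ to $H_0$ in the construction for $H_\lo$. This only shifts the denominators, and all size estimates hold for complex $|\lambda|\le cM^{0.6}$. The transformed operator is $\lambda Q_y+H'(\lambda)$. Differentiate the formal conjugation identity at $\lambda=0$ and take slow parts. This gives
\[
(\widehat Q_y)_\slow=Q_y+\partial_\lambda H'-[H',G_\slow],\qquad G=\cU_\lo^*\partial_\lambda\cU_\lo.
\]

The term of order $m$ in $G$ has size $M^{-0.2m}$. Its first-order term is fast. At second order, its diagonal part vanishes because $G$ is real and anti-Hermitian. The other slow second-order terms contain two operators on empty sites, so they are $O(M^{-1.4})$ on tame vectors. By Lemma \ref{lemOsc}, $G_\slow$ is a function of the charges plus $O(M^{-1.1})$. Since $H'$ is a function of the charges plus $O(M^{1/2})$, the commutator is $O(M^{-0.6})$.

By Cauchy's estimate, the $\lambda$-derivative of the remainder in \eqref{Hprime} is also $O(M^{-0.6})$. Let $u$ be the centre of guide $1$, the only low neighbour of $y$. We have $|\delta_{yu}|\asymp M^{0.6+\mu}$. Differentiating \eqref{q} gives
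\begin{equation}\label{valve}
(\widehat Q_y)_\slow=(\text{function of charges})+\beta_1(b_y-b_u)^*(b_y-b_u)+O(\beta_1)_{bb,b^*b^*}+O(M^{-0.6}),
\end{equation}
with $|\beta_1|\asymp M^{-1/2-5\mu}$. The subscript indicates terms that change the plasmon number by two.

\subsection{Selection rules}

We now use case (II). The operator $H^0$ is the sum of the first two terms of \eqref{Hprime} for the two parts of the system.

\medskip
1. Conserve the column charges and the number of high plasmons. A change in column charges costs $\gtrsim\nu^{0.6}$. Any other fast transition costs $\gtrsim\nu^{1/2}$. The perturbation near high rungs is $O(\nu^{0.1})$, so $\varepsilon=\nu^{-0.4}$. Purely high terms are corrected by $O(\nu^{-0.3})$. Every other correction contains $W$ and is $O(M\nu^{-1.4})$.

With no high plasmons, we are left with four terms: the high part of $\cE_0$, the low operator $H'$, a coupling of the form \eqref{Wprime}, and an operator on the high charges. The last has diagonal part $o(1)$ and off-diagonal part $O(1)$. We construct the remaining unitaries on this subspace and extend them trivially to the high plasmon labels.

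\medskip
2. Ignore \eqref{Wprime} for the moment, and treat the two tensor factors separately.

For the high charges, conserve every $Q_{j,k}$. A local transition with $n_g$ net inward moves across each gate $g$ costs $\sum_g n_gF^0_g+O(w)$. This is $\gtrsim M^{0.1+\mu}$ in absolute value unless all $n_g$ vanish. The operator becomes diagonal, with local corrections $o(1)$, and $T_y$ is conjugated to $T_y+o(1)$.

For the low operator, which already conserves the low charges, conserve the plasmon number in each guide and each valve. By \eqref{low},
\begin{equation}\label{freq}
\Omega(Q_u)=2\sqrt{JM}+\sqrt J\alpha M^{0.1+\mu}+\sqrt Jc_uw+o(1).
\end{equation}
Fast transitions thus cost $\gtrsim M^{0.1+\mu}$, and $\varepsilon=M^{-\mu}$. By \eqref{q} and \eqref{freq}, the one-plasmon operator in a guide is a constant plus $w(\sh+o(1))$. Here $\sh$ is, up to a constant, $\sqrt Jc_u$ plus the Laplacian with weights $16J^{5/2}(c_u-c_{u'})^{-4}$. The construction is local and translation covariant. The operator is therefore periodic away from $z=0$ and from the boundaries, and it repeats with period $P$ along the column. This gives $h_\bullet$, $\lambda_\bullet$ and the claims about $F_{j,k}$.

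We also need the conjugate of \eqref{valve}. Plasmon hopping between adjacent rungs in different guides, or between a guide and its valve, has magnitude $\asymp M^{0.1-4\mu}$. It contributes terms of magnitude $\asymp M^{-5\mu}$ to $S_1$. All other terms of $S_1$, and all later generators, are $O(M^{-6\mu})$.

The centre $u'$ of guide $2$ is the only rung of that guide adjacent to $u$ or $y$. The block of the conjugated $\widehat Q_y$ from guide $1$ to guide $2$, at fixed low charges, is consequently
\begin{equation}\label{block}
\beta_2|u'\rangle\langle u|+O(M^{-1/2-11\mu}),\qquad|\beta_2|\asymp M^{-1/2-10\mu}.
\end{equation}
The leading term is the commutator of $\beta_1b_u^*b_u$ with $S_1$. The corresponding block for any other valve obeys the error bound in \eqref{block}.

\medskip
3. Restore the conjugated coupling \eqref{Wprime}. Conserve the low charges and the plasmon numbers of the valves. For each gate $(j,k)$, also conserve
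\[
m_\inn+\sum_{k'<k}Q_{j,k'}\qquad\text{and}\qquad m_\out-\sum_{k'<k}Q_{j,k'},
\]
where $m_\bullet$ is the number of plasmons in a guide.

A change of low charges costs $\gtrsim M^{0.6}$. Otherwise, a change in the total plasmon number costs $\gtrsim M^{1/2}$. Any remaining transition costs
\[
\sqrt J\,M^{0.1+\mu}\sum_g\Bigl(\alpha_{\mathrm{valve}}\Delta m_{\mathrm{valve}}+\alpha_\inn(\Delta m_\inn+n_g)+\alpha_\out(\Delta m_\out-n_g)\Bigr)+O(w).
\]
This is $\gtrsim M^{0.1+\mu}$ in absolute value exactly when the transition is fast. Lemma \ref{lemNF} applies, and we call its result $H_\env$.

All fast terms in this step come from \eqref{Wprime}. The commutator of a fast term with a slow one is fast. To first order in \eqref{Wprime}, the step therefore only deletes its fast part. Terms of higher order are $O(M^2\nu^{-2})$.

\medskip
4. We read off the assertions. On dilute vectors, a local term meets at most one plasmon. The conservation laws keep the low charges fixed and the empty sites unoccupied. They allow a high charge to move only when a plasmon passes between the guides of the corresponding gate. This is the structure in (a) and (b).

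The local corrections to $\cE_0$ are $o(1)$, so \eqref{cost} holds for $\cE$. Equations \eqref{Wprime} and \eqref{block} give \eqref{Raman}, since $M\nu^{-1.2}\le M^{-19}/\nu$.

With one high plasmon, \eqref{Hprime} and \eqref{q} give the operator in (d), because $\Omega(Q_{j,k})=2\sqrt{JN}+\sqrt Jc_jv+o(1)$ for bounded $k$. The unitaries of Steps 2 and 3 commute with its explicit part, and they keep its remainder local and $O(1)$. The last bounds in (d) follow from \eqref{adm} and \eqref{Hprime}.

The remaining statements about $\cU$ follow from Lemma \ref{lemNF} and the form of the generators.\qed

\begin{thebibliography}{SHOE11}

\bibitem[BDL11]{BDL} S.~Bravyi, D.~P.~DiVincenzo and D.~Loss, \emph{Schrieffer--Wolff transformation for quantum many-body systems}, Ann. Phys. \textbf{326} (2011), 2793--2826.

\bibitem[DH14]{DH} W.~De Roeck and F.~Huveneers, \emph{Asymptotic quantum many-body localization from thermal disorder}, Commun. Math. Phys. \textbf{332} (2014), 1017--1082.

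\bibitem[EG09]{EG} J.~Eisert and D.~Gross, \emph{Supersonic quantum communication}, Phys. Rev. Lett. \textbf{102} (2009), 240501.

\bibitem[EL26]{EL} A.~Elgart and M.~Lemm, \emph{Lieb--Robinson bounds for Bose--Hubbard Hamiltonians via path expansions}, arXiv:2611.02263.

\bibitem[FLS22]{FLS} J.~Faupin, M.~Lemm and I.~M.~Sigal, \emph{On Lieb--Robinson bounds for the Bose--Hubbard model}, Commun. Math. Phys. \textbf{394} (2022), 1011--1037.

\bibitem[KL24]{KL} T.~Kuwahara and M.~Lemm, \emph{Symmetry-enhanced Lieb--Robinson bounds for a class of Bose--Hubbard type Hamiltonians}, arXiv:2405.04672.

\bibitem[KS87]{KiSi} W.~Kirsch and B.~Simon, \emph{Comparison theorems for the gap of Schr\"odinger operators}, J. Funct. Anal. \textbf{75} (1987), 396--410.

\bibitem[KS21]{KS} T.~Kuwahara and K.~Saito, \emph{Lieb--Robinson bound and almost-linear light cone in interacting boson systems}, Phys. Rev. Lett. \textbf{127} (2021), 070403.

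\bibitem[KVS24]{KVS} T.~Kuwahara, T.~V.~Vu and K.~Saito, \emph{Effective light cone and digital quantum simulation of interacting bosons}, Nat. Commun. \textbf{15} (2024), 2520.

\bibitem[LR72]{LR} E.~H.~Lieb and D.~W.~Robinson, \emph{The finite group velocity of quantum spin systems}, Commun. Math. Phys. \textbf{28} (1972), 251--257.

\bibitem[LRZ23]{LRZ} M.~Lemm, C.~Rubiliani and J.~Zhang, \emph{On the microscopic propagation speed of long-range quantum many-body systems}, arXiv:2310.14896.

\bibitem[LRZ25]{LRZ2} M.~Lemm, C.~Rubiliani and J.~Zhang, \emph{On the quantum dynamics of long-ranged Bose--Hubbard Hamiltonians}, arXiv:2505.01786.

\bibitem[NSY19]{NSY} B.~Nachtergaele, R.~Sims and A.~Young, \emph{Quasi-locality bounds for quantum lattice systems. I}, J. Math. Phys. \textbf{60} (2019), 061101.

\bibitem[RSK26]{RSK} C.~Rubiliani, C.~Shang and T.~Kuwahara, \emph{Lieb--Robinson light cones in long-range bosonic systems}, arXiv:2611.00776.

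\bibitem[SHOE11]{SHOE} N.~Schuch, S.~K.~Harrison, T.~J.~Osborne and J.~Eisert, \emph{Information propagation for interacting-particle systems}, Phys. Rev. A \textbf{84} (2011), 032309.

\bibitem[YL22]{YL} C.~Yin and A.~Lucas, \emph{Finite speed of quantum information in models of interacting bosons at finite density}, Phys. Rev. X \textbf{12} (2022), 021039.

\end{thebibliography}

\end{document}
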